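\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\epsilon}

\title{Hamiltonicity of sparse pseudorandom digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $C$ such that every $d$-regular digraph with second singular value at most $d/C$ contains a directed Hamilton cycle.
This is the directed form of a conjecture of Krivelevich and Sudakov, which was proved for undirected graphs by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov.
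More generally, every robust outexpander without small dense sets is Hamiltonian, even if its degrees are bounded.
We deduce a Dirac-type theorem for pseudorandom digraphs, and that all Eulerian orientations of a pseudorandom graph are Hamiltonian.
We also deduce that, for large constant $d$, a random $d$-regular graph a.a.s.\ completes every matching on its vertex set to a Hamilton cycle.
\end{abstract}

\maketitle

\section{Introduction}

The best known sufficient conditions for Hamiltonicity are of two kinds.
Extremal conditions, such as those of Dirac~\cite{Dirac} for graphs and Ghouila-Houri~\cite{GH} for digraphs, require degrees linear in the number of vertices.
Random structures need far fewer edges: for each fixed $d\geq3$, the random $d$-regular graph $G_{n,d}$ is Hamiltonian asymptotically almost surely (a.a.s.)~\cite{RW}, and so is the random $d$-regular digraph~\cite{CFM}.

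The randomly perturbed graphs of Bohman, Frieze and Martin~\cite{BFM} combine the two settings.
Espuny D\'iaz and Gir\~ao~\cite{EG} studied the union of a fixed graph $H$ with $G_{n,d}$ for $d\in\{1,2\}$.
Their question about the minimum degree needed when $d=2$ was answered by Dragani\'c and Keevash~\cite{DK} (see~\cite{HLMM} for regular $H$), and their conjecture about random clique factors was proved by Mao, Yuan and Zhou~\cite{MYZ}.

When $d\geq3$, the graph $H$ can simply be ignored.
The problem changes if the cycle has to use all of $H$, and $H$ is chosen after the random graph.
Suppose that $H$ is a matching, which is the structure underlying the proofs for $d=1$ in~\cite{EG}.
Directing and contracting its edges leads to a question about directed Hamilton cycles.
The resulting digraph is not random, since its short cycles are controlled by an adversary, but its edges are still well distributed.
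One therefore needs a deterministic criterion for Hamiltonicity which applies to digraphs of bounded degree.
In this paper we provide such a criterion.

An \emph{$(n,d,\lambda)$-digraph} is an $n$-vertex digraph with all in- and outdegrees equal to $d\geq1$ whose adjacency matrix has second singular value at most $\lambda$.
The symmetric ones are the usual $(n,d,\lambda)$-graphs.
Krivelevich and Sudakov~\cite{KS} conjectured that an $(n,d,\lambda)$-graph is Hamiltonian once $d/\lambda$ exceeds some absolute constant.
After progress by Glock, Munh\'a Correia and Sudakov~\cite{GMS}, this was proved by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}.
A Dirac-type strengthening followed in~\cite{DKLMPS}, and Brada\v{c} and Janzer~\cite{BJ} allowed much weaker expansion when the degree is at least polylogarithmic.
The arguments for bounded degree rely on P\'osa rotations, which reverse part of a path and so are unavailable in digraphs.
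The previous results on sparse pseudorandom digraphs that we know of, such as those behind the resilience theorems in~\cite{FNNPS,Mon}, need degrees which grow with $n$.
We prove the directed form of the conjecture.

\begin{theorem}\label{thm:spectral}
There is a constant $C$ such that every $(n,d,\lambda)$-digraph with $d\geq C\lambda$ is Hamiltonian.
\end{theorem}

This is a special case of our main result, which involves neither regularity nor eigenvalues.
We write $e(X,Z)$ for the number of edges from $X$ to $Z$, where $X$ and $Z$ may intersect.

\begin{theorem}\label{thm:main}
For every $\nu\in(0,1]$ there exist $\eps>0$ and $n_0$ such that the following holds for all $n\geq n_0$ and $d>0$.
Let $D$ be an $n$-vertex digraph with all in- and outdegrees at most $d$, and suppose that
\begin{enumerate}[label=$(\mathrm{D}\arabic*)$]
\item\label{D1} $e(X,X)\leq\eps d|X|$ for every set $X$ of at most $n^\eps$ vertices, and
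\item\label{D2} $e(X,Z)\geq\nu d\mu$ whenever $|X|+|Z|\geq n-\nu\mu$, where $\mu\coloneqq\min\{|X|,|Z|\}$.
\end{enumerate}
Then, $D$ is Hamiltonian.
\end{theorem}

Condition~\ref{D2} is a robust version of Hall's condition.
With $d=n$, it holds for the robust outexpanders of linear minimum semidegree introduced by K\"uhn, Osthus and Treglown~\cite{KOT}, while~\ref{D1} is automatic.
Thus, Theorem~\ref{thm:main} extends their Hamiltonicity theorem from linear to constant degree.
It has the following further consequences.

\begin{theorem}\label{thm:apps}
For every $\alpha>0$ there is a constant $C$ such that the following hold whenever $d\geq C\lambda$.
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item Every spanning subdigraph of an $(n,d,\lambda)$-digraph with all in- and outdegrees at least $(1/2+\alpha)d$ is Hamiltonian.
\item If $d$ is even, every Eulerian orientation of an $(n,d,\lambda)$-graph is Hamiltonian.
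\item If $G$ is an $(n,d,\lambda)$-graph and $M$ is any matching of the complete graph on $V(G)$, then $M\cup G$ has a Hamilton cycle which contains $M$.
\end{enumerate}
\end{theorem}

Part~(i) is the directed version of the Dirac-type theorem in~\cite{DKLMPS}.
By Friedman's theorem~\cite{Fri}, part~(iii) applies a.a.s.\ to $G_{n,d}$ for every large constant $d$, and it covers all matchings at once.
For perfect matchings, this is the property which Fink~\cite{Fink} established for hypercubes.

The proof passes to a regular spanning subdigraph of logarithmic girth and studies a uniformly random $1$-factor of it.
A switching argument shows that following this $1$-factor is almost the same as following a random walk, which gives enough control to merge its cycles.
Several ingredients have earlier sources.
The local lemma was used over connected sets by Bilu and Linial~\cite{BL}, and to find subgraphs of large girth by Kun~\cite{Kun}.
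Merging the cycles of a $1$-factor goes back to Karp~\cite{Karp}, and the gadget with which we do so is a directed variant of the comparator of Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP}.
Connections by conditioned random walks appear in~\cite{BJ}, uniformly random $1$-factors are studied in~\cite{CDGHMM}, and switchings are surveyed in~\cite{Wor}.

Section~\ref{sect:prelim} collects notation and standard tools.
In Section~\ref{sect:aux} we develop properties of digraphs of large girth, which we use in Section~\ref{sect:girth} to find Hamilton cycles in them.
Theorems~\ref{thm:spectral}--\ref{thm:apps} are deduced in Section~\ref{sect:main}, and Section~\ref{sect:concl} contains some open problems.

\section{Preliminaries}\label{sect:prelim}

\subsection{Notation}

Digraphs have no loops or parallel edges, but may contain both $uv$ and $vu$.
A \emph{$1$-factor} is a spanning subdigraph with all in- and outdegrees equal to $1$, which we identify with its edge set.
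Every regular digraph has one, by K\"onig's theorem.
Distances, balls, neighbours, connectivity and girth refer to the underlying undirected multigraph, and so do paths and cycles unless we call them directed.
The \emph{rank} of a connected graph $H$ is $e(H)-|V(H)|+1$.
We let $B(D)$ be the bipartite graph on two copies of $V(D)$ in which each edge $uv$ of $D$ joins the first copy of $u$ to the second copy of $v$.

We write $\overline X$ for the complement of a vertex set $X$, and $x=y\pm z$ for $|x-y|\leq z$.
The notation $x\ll y$ means that $x$ is sufficiently small in terms of $y$.
Logarithms are natural, and we omit immaterial floors and ceilings.

\subsection{Standard tools}

The following form of the local lemma follows from the asymmetric one~\cite{AS}, since $1-x\geq\ee^{-2x}$ for $0\leq x\leq1/2$.

\begin{lemma}\label{lem:LLL}
Consider finitely many events, each determined by some of a family of independent random variables, and write $E\sim E'$ if $E$ and $E'$ share a variable.
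Suppose there are weights $w_E>0$ such that the numbers $x_E\coloneqq\PP[E]\ee^{w_E}$ satisfy $x_E\leq1/2$ and $\sum_{E'\sim E}x_{E'}\leq w_E/2$ for all $E$.
Then, with positive probability, none of the events occurs.
\end{lemma}

A sum of independent $\{0,1\}$-variables with mean $\mu$ deviates from $\mu$ by at least $t$ with probability at most $2\exp(-t^2/(2\mu+t))$ (Chernoff's bound).
If $A$ is the adjacency matrix of an $(n,d,\lambda)$-digraph and $J$ is the all-ones matrix, then $\|A-dJ/n\|\leq\lambda$.
Hence, for all $X$ and $Z$,
\begin{equation}\label{eq:mixing}
e(X,Z)=d|X||Z|/n\pm\lambda\sqrt{|X||Z|}.
\end{equation}
Cheeger's inequality~\cite{HLW} states that, if every set $U$ of at most half the vertices of an $r$-regular graph is left by at least $\phi r|U|$ edges, then its second largest eigenvalue is at most $(1-\phi^2/2)r$.

Finally, we need Ore's theorem~\cite{Ore}.
Let $B$ be a bipartite graph with parts $V_1,V_2$, and let $f$ be a non-negative integer function on its vertices with $f(V_1)=f(V_2)$.
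Then, $B$ has a spanning subgraph with degrees $f$ if and only if $e_B(X,Z)\geq f(X)-f(V_2\setminus Z)$ for all $X\subseteq V_1$ and $Z\subseteq V_2$.

\section{Properties of regular digraphs of large girth}\label{sect:aux}

Most of our work goes into the following statement.

\begin{theorem}\label{thm:girth}
For all $d\geq4$ and $c>0$, if $n$ is sufficiently large, then every $(n,d,d-3)$-digraph of girth at least $c\log n$ is Hamiltonian.
\end{theorem}

Throughout Sections~\ref{sect:aux} and~\ref{sect:girth}, $D$ is such a digraph, $G$ is its underlying graph and $g\coloneqq c\log n$.
Let $k=\log^2n+O(1)$ be a multiple of $4$.
Set $s_0\coloneqq(\log\log n)^2$ and $s_{i+1}\coloneqq s_i^6$ for $0\leq i\leq6$, and let
\[
m\coloneqq n\ee^{-s_4},\qquad L\coloneqq\ee^{s_5},\qquad N\coloneqq L^3,\qquad\tau\coloneqq s_6,\qquad h\coloneqq\sqrt{\log n}.
\]
Note that $k=2^{o(s_0)}$, $N=2^{o(\tau)}$ and $s_7=(\log n)^{o(1)}$.

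\subsection{Walks and closed subgraphs}

A \emph{walk} always means a non-backtracking walk in $G$.
The union of two distinct walks with the same ends contains a cycle, so their total length is at least $g$.
An \emph{arc} is an edge with a direction of traversal; it is \emph{forward} if this is the direction of the edge in $D$, and \emph{backward} otherwise.
The reverse of an arc $a$ is $\overline a$.
We say that $a$ is \emph{$t$-clear} of a vertex set $X$ if no walk of length at most $t$ with first arc $a$ ends in $X$.
The set $X$ is \emph{$t$-thin} if every ball of radius $t$ contains at most $2^{t/4}$ of its vertices.

We will assign \emph{costs} in $(0,1]$ to the edges, and the cost of a walk or subgraph is the total cost of its edges.
This defines \emph{cost-distances} and \emph{cost-balls}.
A subgraph $T$ is \emph{$t$-closed} if it contains every walk of cost at most $t$ with both ends in $T$.
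It is \emph{$t$-convex} if this holds with all costs equal to $1$.
An \emph{exit} of $T$ is an arc which starts in $T$ and whose edge is not in $T$.

\begin{remark}\label{rem:closed}
Let $T$ be $\rho$-closed.
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item Distinct walks of cost at most $\rho/2$ which begin with exits of $T$ end at distinct vertices outside $T$.
In particular, the cost of such a walk is the cost-distance from its last vertex to $T$.
\item If $T'$ consists of $T$ and some walks of cost at most $x$ starting in $T$, then $T'$ is $(\rho-2x)$-closed.
\end{enumerate}
\end{remark}

For~(i), follow one walk and then the reverse of the other, and cancel any backtracking.
For~(ii), extend a walk with ends in $T'$ to $T$ at both ends, and cancel again.
What remains lies in $T$, and every cancelled edge lies in $T'$.

The next lemma shows that small subgraphs can be built from long paths.

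\begin{lemma}\label{lem:peel}
Let $H\subseteq G$ be connected, with at most $N$ edges and rank $j\geq1$.
Then, there are subgraphs $H_0\subseteq\dots\subseteq H_j\subseteq H$, where $H_0$ is a vertex, such that $H_i$ is obtained from $H_{i-1}$ by adding at most two pendant paths and then a path $Q_i$ of length $h$ which meets the current graph exactly in its two ends.
In particular, $jh\leq e(H)$.
If $H$ is $\tau$-convex, then so are all the $H_i$.
\end{lemma}

\begin{proof}
Obtain $H_j$ by repeatedly deleting leaves from $H$.
Suppose that $H_i$ is connected, with rank $i\geq1$ and minimum degree at least $2$.
It has a $2$-edge-connected component $H'$ of minimum degree at least $2$ in which at most one vertex meets other edges of $H_i$.
If every path of length $2h$ in $H'$ had an internal vertex of degree at least $3$ in $H'$, there would be at least $2^{g/(7h)}>N$ walks of length $g/3$ in $H'$ from one vertex.
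These would have distinct ends, which is impossible.
So some path of length $2h$ in $H'$ has no such vertex.
One of its halves, $Q_i$, has all internal vertices of degree $2$ in $H_i$.

Delete the edges and internal vertices of $Q_i$.
As $Q_i$ lies on a cycle, the result is connected and has rank $i-1$, and only the ends of $Q_i$ can be leaves.
Repeatedly deleting leaves thus removes at most two paths and gives $H_{i-1}$.
Convexity is preserved because a walk of length at most $\tau$ between surviving vertices can neither enter a pendant tree nor traverse $Q_i$.
\end{proof}

\subsection{Bridges}

A walk is \emph{directed} if all its arcs are forward.
Given a $1$-factor $F$, a walk is \emph{alternating} if it alternates between forward arcs outside $F$ and backward arcs of $F$.
Fix one of these two kinds, and call its walks and arcs \emph{admissible}.
A directed walk has $d$ extensions by one step, and an alternating walk has alternately $1$ and $d-1$ extensions.
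The \emph{free walk} from an admissible arc chooses uniformly among the extensions at each step.
The reverse of an admissible walk is admissible in the digraph obtained by reversing all edges, so everything we say applies from either end.

Let $A$ and $\Sigma$ be the adjacency matrices of $D$ and $F$.
Directed walks are counted by powers of $A$.
Alternating walks are counted by powers of $A\Sigma^{\mathsf T}-I$, once we strip at most two arcs from each end.
These two matrices have all row and column sums equal to $d$ and $d-1$, and norms at most $d-3$ and $d-2$ on vectors with sum zero.
Hence, for admissible arcs $a,a'$ and every $j\geq k/4$ of the appropriate parity,
\begin{equation}\label{eq:count}
\text{there are $(1\pm1/n)N_j$ admissible walks of length $j$ from $a$ to $a'$.}
\end{equation}
Here $N_j$ depends only on $j$, the kind of walk and whether $a$ is forward; in particular, it does not depend on $F$.
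For directed walks, $N_j=d^{j-2}/n$.

A \emph{bridge} from $a$ to $a'$ is an admissible walk $v_0\dots v_{k'}$ with first arc $a$ and last arc $a'$, where $k'=k$ if the parity allows it and $k'=k+1$ otherwise.
A \emph{random bridge} is a uniformly random one.
We call $v_i$ \emph{$t$-central} if $t<i<k'-t$.

\begin{lemma}\label{lem:bridge}
Let $s_0\leq t\leq g/3$, let $X$ be $t$-thin, and let $\approx$ be a symmetric relation under which each vertex is related to at most $2^{t/4}$ vertices.
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item A random bridge has a $t$-central vertex in $X$ with probability at most $2^{-t/5}$.
\item With probability at least $1-2^{-t/5}$, a random bridge has no positions $i,j$ such that $j-i\geq t$, $v_i\approx v_j$, and one of $v_i,v_j$ is $t$-central.
\item Consider random bridges whose first arcs are distinct and start in $X$, and whose last arcs are distinct and end in $X$.
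For each vertex $v$, the expected number of them in which $v$ is $t$-central is at most $2^{-t/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a free walk and $i>t$, and condition on $v_0,\dots,v_{i-t}$.
By the girth, distinct continuations give distinct values of $v_i$.
So $v_i$ takes each value with probability at most $2^{1-t/2}$, and it lies within distance $t$ of $v_{i-t}$.
Therefore,
\begin{equation}\label{eq:spread}
v_i\text{ lies in any given $t$-thin set with conditional probability at most }2^{1-t/4}.
\end{equation}
By~\eqref{eq:count}, each event concerning the first two thirds of a random bridge is at most twice as likely as for the free walk.
The same holds for the last two thirds and the reversed free walk.
It also holds for the first and last thirds jointly, compared with two independent free walks.

Now~(i) follows from~\eqref{eq:spread} by a union bound.
So does~(ii), because any two positions lie both in the first two thirds, both in the last two thirds, or one in each outer third.
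In the last case, we condition on one outer third and apply~\eqref{eq:spread} to a central vertex in the other.
The total probability is $O(k^22^{-t/4})\leq2^{-t/5}$.

For~(iii), let $a^*$ be an arc ending at $v$, and let $t<i\leq2k'/3$.
The probability that the free walk from $a$ has $a^*$ as its $i$th arc is at most $d$ times the probability that the reversed free walk from $\overline{a^*}$ has $\overline a$ as its $i$th arc.
Indeed, both count the same walks, and the total numbers of extensions differ by a factor of at most $d$.
By~\eqref{eq:spread}, the sum over our first arcs $a$ is at most $d2^{1-t/4}$.
Summing over $a^*$ and $i$, and arguing likewise from the other end, gives $O(k2^{-t/4})$.
\end{proof}

Let $s_0\leq b\leq s_6$.
We call a subgraph $T$, together with a choice of costs, \emph{$b$-tame} if the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Of any two consecutive edges of an admissible walk, one has cost $1$.
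Every cost-ball of radius $x\geq1$ has at most $2^{bx}$ vertices.
\item\label{T2} $T$ is $b^5$-closed and contains every cycle of cost at most $b^5$.
Every cost-ball of radius $b^5/2$ contains at most $2^b$ vertices of $T$.
\end{enumerate}
With unit costs, \ref{T1} and the condition on cycles are automatic.

\begin{lemma}\label{lem:route}
Let $T$ be $b$-tame and let $Z$ be $s_0$-thin.
Let $(a_i,a_i')$ be pairs of admissible arcs such that all the $a_i$ and $\overline{a_i'}$ are distinct exits of $T$ which are $s_0$-clear of $Z$.
Then, there are bridges $W_i$ from $a_i$ to $a_i'$ such that all their internal vertices are distinct and lie outside $V(T)\cup Z$, and $T\cup\bigcup_iW_i$ is $b$-closed.
\end{lemma}

\begin{proof}
Let $t\coloneqq b^3$, and let $X$ be the set of vertices at cost-distance at most $2t$ from $T$.
A ball of radius $b^5/3$ contains at most $2^{b+2bt}$ vertices of $X$, so $X$ is $(b^5/3)$-thin.
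Write $u\approx v$ if the cost-distance between $u$ and $v$ is at most $b$.
Call a bridge \emph{good} if its internal vertices avoid $Z$, its $(b^5/3)$-central vertices avoid $X$, and no two of its $t$-central vertices at least $t$ positions apart are related.
By Lemma~\ref{lem:bridge}(i) and~(ii), a random bridge from $a_i$ to $a_i'$ is good with probability at least $1/2$.

Choose the $W_i$ independently and uniformly among the good bridges.
For $i\neq j$, let $E_{ij}$ be the event that a $t$-central vertex of $W_i$ is related to a $t$-central vertex of $W_j$.
As $V(T)$ is $t$-thin, Lemma~\ref{lem:bridge}(iii) gives
\[
\sum_{j}\PP[E_{ij}]\leq4k2^{b^2}2^{-t/5}=o(1).
\]
By Lemma~\ref{lem:LLL} with unit weights, there is a choice for which no $E_{ij}$ holds.

By~\ref{T1} and Remark~\ref{rem:closed}(i), a vertex $p\leq b^5/3$ steps from an end of a bridge has cost-distance between $(p-1)/2$ and $p$ from $T$.
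So all $t$-central vertices have cost-distance at least $t/2$ from $T$, and all vertices of a bridge in $X$ are at most $5t$ steps from an end.
Let $T'$ consist of $T$ and the first and last $5t$ edges of each bridge.
By Remark~\ref{rem:closed}, $T'$ is $b$-closed, and these segments are pendant paths which are disjoint outside $T$.

Now let $Q$ be a walk of cost at most $b$, possibly of length $0$, each of whose ends is a vertex of $T$ or a position on a bridge.
If one end is in $T$ or is not $t$-central, then both lie in $X$, and hence in $T'$.
Thus, $Q\subseteq T'$.
Otherwise, both ends are $t$-central, so they are on the same bridge and fewer than $t$ positions apart.
Then $Q$ is the subwalk between them, as otherwise there would be a cycle of cost at most $t+b$ avoiding $T$, contrary to~\ref{T2}.
This proves closedness, and the case of length $0$ shows that the internal vertices are distinct.
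\end{proof}

We can now change a $1$-factor in any way we like on a tame subgraph.

\begin{lemma}\label{lem:patch}
Let $F$ be a $1$-factor, and let $T$ be $b$-tame for the alternating walks of $F$.
Let $\Phi$ be a set of edges meeting $V(T)$ which contains exactly one in-edge and one out-edge at each vertex of $T$.
Suppose that each exit of $T$ whose edge is in $F\triangle\Phi$ is $s_0$-clear of an $s_0$-thin set $Z$.
Then, there are a $1$-factor $F^*$ and a $b$-closed subgraph $T^*\supseteq T$ such that
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item $F^*$ agrees with $\Phi$ on the edges meeting $V(T)$, and with $F$ on the edges outside $T^*$;
\item $V(T^*)\setminus V(T)$ is disjoint from $Z$, and
\item every cycle of $F^*$ contained in $T^*$ is contained in $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $T$ is an induced subgraph.
Let $\Delta$ be the set of edges of $F\triangle\Phi$ which meet $V(T)$.
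At each vertex of $T$, the set $\Delta$ has either no out-edge, or one from $F$ and one from $\Phi$.
Pair up these two edges, and do the same for in-edges.
Following the pairs splits $\Delta$ into closed alternating walks in $T$, and alternating walks which enter $T$ by their first arc $a_i'$ and leave it by their last arc $a_i$.

Apply Lemma~\ref{lem:route} to the pairs $(a_i,a_i')$, and set $T^*\coloneqq T\cup\bigcup_iW_i$ and $F^*\coloneqq F\triangle(\Delta\cup\bigcup_iE(W_i))$.
At each internal vertex of a bridge, one in-edge or one out-edge is exchanged for another.
So $F^*$ is a $1$-factor satisfying~(i) and~(ii).
A cycle of $T^*$ which is not in $T$ contains a whole bridge, but only every other edge of a bridge is in $F^*$.
This gives~(iii).
\end{proof}

\section{Hamilton cycles in digraphs of large girth}\label{sect:girth}

We first build a sparse subgraph $S$ which can merge all cycles of a $1$-factor that pass through it.
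It then suffices to find a suitable $1$-factor all of whose cycles meet $S$.
A uniformly random one comes close: its stretches between visits to $S$ are short, and the cycles which miss $S$ lie in small, well separated clusters.
We redesign the $1$-factor on these clusters and complete it using Lemma~\ref{lem:patch}.
The costs will ensure that this last step creates no new cycle which misses $S$.

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
We proceed in four steps.

\medskip\noindent\textbf{Step 1: the merging structure.}
Fix a $1$-factor $F_0$, and greedily choose $m$ vertices at pairwise distance greater than $s_3$.
They form an $s_2$-tame subgraph with unit costs.
Lemma~\ref{lem:route} gives an alternating cycle of length $k$ through each of them, such that these cycles are disjoint and their union is $s_2$-convex.

Let $q\coloneqq k/2$, which is even.
Each cycle has vertices $u_1,w_1,\dots,u_q,w_q$ and edges $u_jw_j$ and $u_{j+1}w_j$, with indices modulo $q$.
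The union of the cycles is $s_1$-tame, since a ball of radius $s_1^5/2$ meets it in at most one path.
Apply Lemma~\ref{lem:route} again, now to directed walks.
Join $w_j$ to $u_{j+2}$ for $1\leq j\leq q-2$ in each cycle, and join $w_q$ in the $i$th cycle to $u_1$ in the $(i+1)$th for $i<m$.
Let $S$ be the resulting subgraph, and let $\Pi$ consist of all its edges except those of the form $u_{j+1}w_j$.

The set $\Pi$ forms disjoint directed paths which cover $V(S)$, and a $1$-factor containing $\Pi$ contains no other edge of $S$.
We call the first vertices of these paths \emph{entries}.
There are at least $m$ entries, and they have no in-edges in $S$.
With $s\coloneqq s_1/4$, we have the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $S$ is $4s$-convex, and a ball of radius $t\leq2s$ contains at most $(2t+1)^2$ of its vertices.
\item\label{S2} Every walk of length $2s$ which avoids $V(S)$ has an arc which is $2s$-clear of $V(S)$.
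\item\label{S3} If a $1$-factor contains $\Pi$ and all its cycles meet $S$, then $D$ is Hamiltonian.
\end{enumerate}

Indeed, by convexity, a ball as in~\ref{S1} meets $S$ in a path, or in a subpath of one of our cycles with at most one pendant path at each vertex.

For~\ref{S2}, suppose that the first arc begins a walk $Q$ of length at most $2s$ to $V(S)$.
Our walk must leave $Q$, and the arc by which it does so is $2s$-clear by convexity.

For~\ref{S3}, consider one of our cycles together with its paths from $w_j$ to $u_{j+2}$.
With the edges $u_jw_j$, they form two directed paths, from $u_1$ to $w_{q-1}$ and from $u_2$ to $w_q$.
With the edges $u_{j+1}w_j$ instead, they form two directed paths on the same vertices, from $u_1$ to $w_q$ and from $u_2$ to $w_{q-1}$.
So, if the first two paths lie in different cycles of a $1$-factor, this exchange merges those cycles.
Treat our $m$ cycles in turn, making the exchange whenever it merges two cycles.
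Owing to the paths between consecutive cycles, all of $V(S)$ ends up in one cycle, which is then a Hamilton cycle.

\medskip\noindent\textbf{Step 2: following a random $1$-factor.}
Let $\Phi_0$ consist of $\Pi$, an in-edge at each entry and an out-edge at the last vertex of each path of $\Pi$.
By~\ref{S1}, $S$ is $s_0$-tame with unit costs.
Lemma~\ref{lem:patch}, applied to $F_0$ and $\Phi_0$ with $Z=\varnothing$, shows that some $1$-factor contains $\Pi$.
Let $F$ be a uniformly random such $1$-factor.

Call a vertex $v\notin V(S)$ \emph{unconstrained} if, for all edges $vw$ and $zw$ of $D$ with $z\neq v$, the arc from $w$ to $z$ is $s_0$-clear of $V(S)$.
This holds if any of the following does:
\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} some forward arc ending at $v$ is $(s_0+2)$-clear of $V(S)$;
\item\label{U2} $v$ is at distance greater than $s_0+1$ from $S$;
\item\label{U3} a directed path of length at most $s$ leads from $v$ to an entry.
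\end{enumerate}
In the last case, following the path backwards from the entry and then on to $w$ and $z$ gives a short walk which begins with an exit of $S$, so~\ref{S1} applies.
Let $\eta\coloneqq2^{-s_0/6}$, and note that $k\eta=o(1)$.

\begin{claim}\label{cl:step}
Let $Y$ be a set of at most $2N$ vertices.
Let $\Pi'\supseteq\Pi$ be contained in some $1$-factor, with all edges of $\Pi'\setminus\Pi$ inside $Y$.
Let $v$ be unconstrained, and suppose that all forward arcs from $v$ are $\tau$-clear of $Y$.
Then, each out-edge $vw$ satisfies $\PP[vw\in F\mid\Pi'\subseteq F]=(1\pm\eta)/d$.
\end{claim}

\begin{proof}
Let $\Omega(w)$ be the set of $1$-factors containing $\Pi'\cup\{vw\}$, and fix two outneighbours $w\neq w'$ of $v$.
For $F_1\in\Omega(w')$, let $zw$ be the edge of $F_1$ into $w$.
Consider the alternating bridges from the backward arc $(w,z)$ to any forward arc $(z',w')$ with $z'\neq v$.
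By~\eqref{eq:count}, their number is $(1\pm1/n)(d-1)N_k$.

The arcs $(w,z)$ and $(w',z')$ are $s_0$-clear of the $s_0$-thin set $V(S)$.
They are also $(\tau-1)$-clear of the $(\tau-1)$-thin set $Y\cup\{v,w,w'\}$.
By Lemma~\ref{lem:bridge}(i), all but a fraction $O(2^{-s_0/5})$ of the bridges have no internal vertex in these sets.
The same is true of having no repeated vertex.
For this, apply Lemma~\ref{lem:bridge}(ii) to equality with $t=s_0$; the remaining pairs of positions are joined by short walks, along the bridge or through $v$, and so are distinct by the girth.

Each bridge $W$ with these properties forms an alternating cycle with $vw$ and $vw'$, and this cycle has no edge in $\Pi'$.
Switching $F_1$ along it gives some $F_2\in\Omega(w)$.
The reverse of $W$ is a bridge of the same type for $F_2$, with $w$ and $w'$ interchanged, and together with $F_2$ it determines $F_1$.
Double counting yields $|\Omega(w')|\leq(1+O(2^{-s_0/5}))|\Omega(w)|$.
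As $w$ and $w'$ were arbitrary, the claim follows.
\end{proof}

The same proof gives the corresponding statement about in-edges, with all directions reversed.

\medskip\noindent\textbf{Step 3: typical properties.}
Give the edges of $F\setminus\Pi$ cost $1/L$ and call them \emph{cheap}.
All other edges have cost $1$ and are \emph{expensive}.
The cheap edges form disjoint directed paths and cycles, and a vertex of $S$ meets at most one of them.
Let $\rho\coloneqq s_7$ and $j_0\coloneqq\log n$.

\begin{claim}\label{cl:long}
A.a.s.\ $F$ contains no $\tau$-convex path of length at least $\sqrt L$ which avoids $V(S)$.
\end{claim}

\begin{proof}
Fix a vertex $x_0$ and reveal its successors $x_1,x_2,\dots$ in $F$.
Stop at $x_i$ if $x_i\in V(S)$, or if some forward arc from $x_i$ is not $\tau$-clear of $\{x_0,\dots,x_i\}$.
Along a path as in the claim, the process does not stop.
So it suffices to show that it makes $\sqrt L$ steps with probability at most $n^{-2}$.

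From any moment, by~\ref{S2}, within $2s$ steps the process either stops or traverses an arc $a$ which is $2s$-clear of $V(S)$.
Suppose it has just traversed such an arc.
For each entry, fix a forward arc ending there, and consider the directed bridges from $a$ to this arc.
By~\ref{S1}, the set of vertices within distance $s_0+1$ of $S$ is $s$-thin.
By Lemma~\ref{lem:bridge}(i), at least half of the bridges have no $s$-central vertex in this set.
All internal vertices of such a bridge are unconstrained: use~\ref{U1} for the first $s$, \ref{U3} for the last $s$, and~\ref{U2} for the others.
By~\eqref{eq:count}, we obtain at least $md^{k-2}/(4n)$ such bridges in total.

For the analysis, continue the process with uniformly random forward steps if it stops.
By Claim~\ref{cl:step}, it then follows each of these bridges with probability at least $((1-\eta)/d)^{k-1}$, and in that case it has stopped by the end of the bridge.
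Hence, from any moment, the process stops within $2k$ steps with conditional probability at least $m/(10dn)$.
It therefore makes $\sqrt L$ steps with probability at most
\[
\bigl(1-\ee^{-s_4}/(10d)\bigr)^{\sqrt L/(2k)}\leq n^{-2}.\qedhere
\]
\end{proof}

An \emph{ear} of a subgraph $H$ is a path with both ends in $H$, or a cycle through a vertex of $H$, which has no edge and no other vertex in $H$.

\begin{claim}\label{cl:rank}
A.a.s.\ every connected subgraph of $G$ of cost at most $10j_0\rho$ has rank less than $j_0$.
\end{claim}

\begin{proof}
Suppose some subgraph violates the claim.
It has at most $L^2$ edges.
Add ears of length at most $\tau$ for as long as possible.
After $L^2$ ears we would have at most $(\tau+1)L^2\leq N$ edges and rank at least $L^2$, contrary to Lemma~\ref{lem:peel}.
So we reach a $\tau$-convex graph $H$ with at most $N$ edges and some rank $j\geq j_0$.
Each ear increases the rank, so $H$ has at most $10j\rho$ expensive edges.

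Take $H_0,\dots,H_j$ and $Q_1,\dots,Q_j$ from Lemma~\ref{lem:peel}.
List the edges of $H_j$ path by path, traversing each of the at most $3j$ paths from a vertex which has already appeared.
Call a step \emph{irregular} if it is the first of its path, or if its edge or the previous edge is expensive.
There are at most $23j\rho$ irregular steps.
At every other step, the previous edge is in $F$, and the new edge is the other edge of $F$ at the current vertex.

The \emph{code} of this list records the vertex $H_0$ and the number of steps.
For each irregular step, it records its position in the list, the index of its first vertex among the earlier vertices, and which of the $2d$ edges is taken.
For each $Q_i$, it records the position at which $Q_i$ begins and the indices of its two ends.
For given $j$, there are at most $nN^{100j\rho}$ codes.

Fix a code, and try to reconstruct the list from it while revealing $F$.
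Irregular steps are prescribed.
At a regular step, we first check that the previous edge is in $F$, and then reveal the next edge.
When $Q_i$ begins, its ends are known, and they determine $Q_i$ because $h<g/2$.
We abort if a check fails, if we deviate from $Q_i$, or if the code cannot be followed.
Until we abort, all that we know about $F$ is that it contains $\Pi$ and certain listed edges.

Call a regular step on some $Q_i$ a \emph{test} if Claim~\ref{cl:step}, or its reversed form, applies to the edge being revealed, with $Y$ the set of vertices listed so far.
Each test is passed with conditional probability at most $1/2$.
So a given code passes $jh/(5s)$ tests with probability at most $2^{-jh/(5s)}$.

We check that the code of $H$ does pass this many tests.
Split the first $h-\tau$ edges of each $Q_i$ into groups of $3s$ consecutive edges.
There are at least $jh/(4s)$ groups, so at least $jh/(5s)$ of them contain only cheap edges.
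Such a group is a directed path; by symmetry, suppose it is traversed forwards.
Its internal vertices avoid $S$, so by~\ref{S2} and~\ref{U1} one of them, $v$, is unconstrained.
Since $H_i$ is $\tau$-convex, a walk of length at most $\tau$ from $v$ to $Y$ lies in $H_i$.
If it begins with a forward arc, it must run ahead along $Q_i$, and then it cannot reach $Y$.
Thus, the step from $v$ is a test.

The probability that the claim fails is therefore at most
\[
\sum_{j\geq j_0}nN^{100j\rho}2^{-jh/(5s)}=o(1),
\]
since $s\rho\log N=o(h)$ and $j_0=\log n$.
\end{proof}

From now on, fix $F$ satisfying both claims.
We observe that
\begin{equation}\label{eq:short}
\text{every path or cycle of cheap edges has cost at most $1$.}
\end{equation}
Otherwise, take a cheap path of length $L$, and add ears of length at most $\tau$ for as long as possible.
By Claim~\ref{cl:rank}, fewer than $j_0$ ears are added.
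So some subpath of length $L/(3j_0)$ contains no end of an ear.
Removing $\tau+1$ edges from each of its ends leaves a $\tau$-convex path which contradicts Claim~\ref{cl:long}.

\medskip\noindent\textbf{Step 4: removing the cycles which miss $S$.}
We construct a subgraph $H$, starting from the empty graph.
While possible, add a \emph{piece} of cost at most $\rho$ which is either an ear of $H$ or a cycle disjoint from $H$.
At the end, $H$ is $\rho$-closed and contains every cycle of cost at most $\rho$.

A component made of $p$ pieces has rank at least $(p+1)/2$.
Indeed, this holds for a cycle, and it is preserved both by adding an ear to a component and by joining two components with an ear.
The first component to reach $2j_0$ pieces would have at most $4j_0$ pieces, contradicting Claim~\ref{cl:rank}.
So every component of $H$ has cost at most $2j_0\rho$, and hence at most $L^2$ vertices.

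By~\ref{S1}, each vertex starts at most one path of length at most $s_0$ which meets $V(S)$ exactly in its last vertex.
Let $T$ consist of $H$ and all such paths starting in $H$.
By Remark~\ref{rem:closed}, $T$ is $(\rho-2s_0)$-closed and its components have at most $N$ vertices.
Moreover,
\begin{equation}\label{eq:exits}
\text{every exit of $T$ whose edge is not in $S$ is $s_0$-clear of $V(S)$.}
\end{equation}
For exits starting in $S$ this follows from~\ref{S1}, and for the others from the definition of $T$.

A path of cost at most $x$, where $x\geq1$, splits into at most $4x$ parts, each of which is an expensive edge or a cheap path of length at most $L$.
So cost-balls of radius $x$ have at most $(3L)^{4x}\leq2^{s_6x}$ vertices.
Also, a cost-ball of radius $s_6^5/2$ meets at most one component of $T$.
Hence, $T$ is $s_6$-tame for the alternating walks of $F$.

\begin{claim}\label{cl:design}
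For every $U\subseteq V(T)\setminus V(S)$, there is a set $\Phi\supseteq\Pi$ of edges meeting $V(S)\cup U$ which has exactly one in-edge and one out-edge at each vertex of $V(S)\cup U$, and which contains no cycle inside $U$.
\end{claim}

\begin{proof}
We use induction on $|U|$, starting with $\Phi_0$ when $U=\varnothing$.
Let $U\neq\varnothing$.
In this proof, degrees refer to $G[V(S)\cup U]$.

Suppose some $v\in U$ has degree at most $1$.
Applying induction to $U\setminus\{v\}$ decides the status of at most one edge at $v$.
We complete the choice at $v$ using edges which leave $V(S)\cup U$.
No cycle inside $U$ passes through $v$.

Suppose next that two adjacent vertices $v,v'\in U$ have degree $2$.
Apply induction to $U\setminus\{v,v'\}$, and leave the edge between $v$ and $v'$ out of $\Phi$.
Each of $v,v'$ has one further decided edge.
As $d\geq3$, we can again complete the choice using edges which leave $V(S)\cup U$.
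Any cycle inside $U$ through $v$ or $v'$ would use the omitted edge.

It remains to show that one of these cases occurs, so suppose not.
Call an arc of $G[V(S)\cup U]$ \emph{open} if it starts in $U$ and is $5$-clear of $V(S)$.
By~\ref{S1}, at most one arc from a vertex of $U$ is not $5$-clear, so an open arc exists.
An open arc begins at least four walks of length $5$ inside $U$, since one of any two consecutive vertices has degree at least $3$.
By~\ref{S1} again, at most one of these walks ends with an arc which is not open.
Iterating gives $3^{g/10}$ walks inside $U$ of length less than $g/2$ from one vertex.
Their ends are distinct and, as $T$ is induced, lie in one component of $T$.
This is impossible because $3^{g/10}>N$.
\end{proof}

Apply Claim~\ref{cl:design} with $U=V(T)\setminus V(S)$, and keep only the edges of $\Phi$ which meet $V(T)$.
Among the edges meeting $V(T)$, the sets $F$ and $\Phi$ agree on those of $S$.
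So, by~\eqref{eq:exits}, Lemma~\ref{lem:patch} applies with $Z=V(S)$.
It gives $F^*$ and $T^*$, and its conclusions~(i) and~(ii) imply that $\Pi\subseteq F^*$.

Suppose that a cycle $R$ of $F^*$ misses $S$.
Its edges outside $T^*$ are cheap edges of $F$.
If these are all its edges, then $R\subseteq H\subseteq T^*$ by~\eqref{eq:short}, which is absurd.
Otherwise, each maximal run of such edges has both ends in $T^*$ and cost at most $1$, by~\eqref{eq:short}.
As $T^*$ is $s_6$-closed, there is no such run, and $R\subseteq T^*$.
Lemma~\ref{lem:patch}(iii) now gives $R\subseteq T$, so $R$ is a cycle of $\Phi$ inside $U$.
This contradicts Claim~\ref{cl:design}.
Therefore, all cycles of $F^*$ meet $S$, and $D$ is Hamiltonian by~\ref{S3}.
\end{proof}

\section{Hamilton cycles in sparse outexpanders}\label{sect:main}

To deduce Theorem~\ref{thm:main}, we reduce the degrees while preserving the distribution of the edges.
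Once the degrees are bounded, \ref{D1} allows us to destroy all short cycles as well.

\begin{lemma}\label{lem:sample}
Let $d$ be sufficiently large, let $D$ be a digraph with all in- and outdegrees at most $2d$, and let $d^{1/20}\leq K\leq d$ and $p\coloneqq K/d$.
Then, $D$ has a spanning subdigraph $D'$ in which every in- and outdegree is within $K^{3/4}$ of $p$ times its value in $D$, and
\[
e_{D'}(X,Y)=pe_D(X,Y)\pm K^{3/4}(|X|+|Y|)\qquad\text{for all }X,Y\subseteq V(D).
\]
If, moreover, $K=d^{1/20}$ and $e_D(X,X)\leq d^{4/5}|X|$ whenever $|X|\leq(4d)^{g+1}$, then $D'$ can be chosen to have girth greater than $g$.
\end{lemma}

\begin{proof}
Keep each edge independently with probability $p$.
Regard $X$ and $Y$ as subsets of the two parts of $B(D)$.
Both the edge count and the permitted error are additive over the components which they induce, so we need only consider pairs inducing a connected graph.
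Take a bad event of weight $|X|+|Y|$ for each such pair, and one of weight $1$ for each in- or outdegree.
By Chernoff's bound, such an event of weight $w$ has probability at most $2\ee^{-\sqrt Kw/5}$.
A vertex of $B(D)$ lies in at most $(2\ee d)^w$ connected sets of size $w$.
So, in the notation of Lemma~\ref{lem:LLL}, the events involving a given vertex of $D$ satisfy $\sum x_E\leq d^{-2}$.

For the last assertion, add an event of weight $j$ for the survival of each cycle of length $j$, where $2\leq j\leq g$.
Fix a vertex $v$.
The ball of radius $g$ around $v$ has at most $(4d)^{g+1}$ vertices.
By repeatedly removing a vertex of minimum degree, we can give its edges an auxiliary orientation with outdegrees at most $2d^{4/5}$.
Each cycle can be traversed so that at least half of its edges agree with this orientation.
Hence, at most
\[
2^j(2d^{4/5})^{j/2}(4d)^{j/2}\leq(6d^{9/10})^j
\]
cycles of length $j$ contain $v$.
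Their events contribute at most $\sum_{j\geq2}(6\ee d^{-1/20})^j$ to the sum at $v$, and this tends to $0$ as $d$ grows.

An event of weight $w$ involves at most $w$ vertices.
Two events which share an edge involve a common vertex, unless both concern degrees; each degree event shares edges with at most $2d$ others of its type.
Thus, Lemma~\ref{lem:LLL} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $1/n_0\ll c\ll\eps\ll1/d_0\ll\nu$.
By~\ref{D2}, $D$ has an edge, and applying~\ref{D1} to its ends gives $d\geq1/(2\eps)\geq2d_0$.

Call $D'\subseteq D$ a \emph{$(K,\delta)$-sample} if it satisfies the two estimates of Lemma~\ref{lem:sample} with $\delta K$ in place of $K^{3/4}$.
If $\delta\leq1$, applying that lemma to a $(K,\delta)$-sample, with $K$ and $K'$ in the roles of $d$ and $K$, gives a $(K',\delta+K'^{-1/4})$-sample of $D$.
By repeated halving, we obtain a $(K_1,10K_1^{-1/4})$-sample $D_1$ with $d_0\leq K_1<2d_0$.
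By~\ref{D1}, every set $X$ of at most $n^\eps$ vertices spans at most $K_1^{4/5}|X|$ edges of $D_1$.

Let $K_2\coloneqq K_1^{1/20}$ and $K_3\coloneqq\nu^2K_2/20$.
Two more applications of the lemma give $D_3\subseteq D_2\subseteq D_1$, where $D_2$ has girth greater than $c\log n$ and $D_i$ is a $(K_i,\nu/8)$-sample for $i\in\{2,3\}$.
For all $X$, $Z$ and $\mu$ as in~\ref{D2}, we have
\begin{equation}\label{eq:inherit}
e_{D_i}(X,Z)\geq\nu K_i\mu/2\qquad\text{for }i\in\{2,3\}.
\end{equation}
To see this, assume by symmetry that $|X|\leq|Z|$, so that $|\overline Z|\leq2|X|$.
Then $e_{D_i}(X,Z)$ is the sum of the outdegrees in $X$ minus $e_{D_i}(X,\overline Z)$, and the total error is at most $4(\nu/8)K_i|X|$.

Let $r\coloneqq\lfloor\nu K_2/2\rfloor$.
All in- and outdegrees of $D_3$ are at most $2K_3\leq\nu r/2$.
We claim that there is an $r$-regular digraph $D_4$ with $D_3\subseteq D_4\subseteq D_2$.
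By Ore's theorem, applied to $B(D_2\setminus D_3)$, it suffices to show for all $X$ and $Z$ that
\[
e_{D_2}(X,Z)\geq r\theta+e_{D_3}(\overline X,\overline Z),\qquad\text{where }\theta\coloneqq|X|+|Z|-n.
\]
The smaller of $\overline X$ and $\overline Z$ has size $\mu-\theta$, so the right-hand side is at most $r\theta+\nu r(\mu-\theta)/2$.
If $\theta\geq-\nu\mu$, this is at most $r\mu$, and~\eqref{eq:inherit} applies.
Otherwise, it is at most $0$.

Now take subsets $X$ and $Y$ of the two parts of $B(D_4)$ with $|X|+|Y|\leq n$.
If $|X|\geq|Y|$, then~\eqref{eq:inherit} gives
\[
e_{D_4}(X,\overline Y)\geq\nu K_3|X|/2\geq(\nu^2/40)r(|X|+|Y|),
\]
and the case $|Y|\geq|X|$ is symmetric.
The second largest eigenvalue of $B(D_4)$ is the second singular value of $D_4$.
By Cheeger's inequality, it is at most $(1-\nu^4/3200)r\leq r-3$.
Since $4\leq r\leq d_0$, Theorem~\ref{thm:girth} shows that $D_4$ is Hamiltonian.
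\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:spectral} and~\ref{thm:apps}]
Theorem~\ref{thm:spectral} is a special case of Theorem~\ref{thm:apps}(i), so we prove the three parts of the latter.
Looking at single entries of $A-dJ/n$ shows that $\lambda\geq\max\{d/n,1-d/n\}$.
Thus, $n\geq C$ and $d\geq C/2$.
In each part we apply Theorem~\ref{thm:main} with a constant $\nu$, and then take $C$ large.
Condition~\ref{D1} is immediate from~\eqref{eq:mixing}.
For~\ref{D2}, by symmetry, we may assume that $|X|\leq|Z|$, so that $|\overline Z|\leq(1+\nu)|X|$.

(i) Let $\nu\coloneqq\alpha/2$, where we may assume $\alpha\leq1/2$.
Either $|\overline Z|\leq n/2$ or $|X|\leq n/2$, so $|\overline Z|\leq(1+\nu)n/2$.
By~\eqref{eq:mixing}, the number of edges of the subdigraph from $X$ to $Z$ is at least
\[
(1/2+\alpha)d|X|-(1+\nu)d|X|/2-2\lambda|X|\geq\nu d|X|.
\]

(ii) Let $\nu\coloneqq10^{-4}$, and suppose that the orientation $D$ has $e_D(X,Z)<\nu d|X|$.
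Then, $e_D(X,\overline Z)\geq(1/2-\nu)d|X|$.
By~\eqref{eq:mixing}, this implies $|\overline Z|\geq2n/5$, so $|Z|\geq|X|\geq n/3$.
Counting the edges into $\overline Z$ gives $e_D(\overline X,\overline Z)\leq2\nu dn$.
All edges inside $X\cap Z$ go from $X$ to $Z$, so~\eqref{eq:mixing} gives $|X\cap Z|\leq n/10$.
Hence, $X\setminus Z$ and $Z\setminus X$ both have size at least $n/5$.
Every edge between them goes from $X$ to $Z$ or from $\overline X$ to $\overline Z$, so there are at most $3\nu dn$ such edges.
This contradicts~\eqref{eq:mixing}.

(iii) Regard the edges of $M$ and the uncovered vertices as $n'\geq n/2$ disjoint paths, and direct each of them independently at random.
An uncovered vertex is both the first and the last vertex of its path.
A given vertex has fewer than $d/3$ neighbours in $G$ among the first vertices, or among the last vertices, with probability $\ee^{-\Omega(d)}$.
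Each of these events shares variables with $O(d^2)$ others.
By Lemma~\ref{lem:LLL}, there is a choice of directions for which none occurs.

Let $D$ be the digraph on these paths in which $PP'$ is an edge if $P\neq P'$ and the last vertex of $P$ is adjacent in $G$ to the first vertex of $P'$.
A Hamilton cycle of $D$ gives the cycle we want.
We verify~\ref{D2} with $\nu\coloneqq1/10$, noting that $|Z|\geq n'/2.1\geq n/5$.
If $|X|\leq n/10$, then~\eqref{eq:mixing} for $G$ gives
\[
e_D(X,Z)\geq(d/3-1)|X|-e_D(X,\overline Z)\geq(d/3-1-0.11d-2\lambda)|X|\geq\nu d|X|.
\]
If $|X|>n/10$, it gives $e_D(X,Z)\geq d|X|/5-\lambda n-|X|\geq\nu d|X|$.
\end{proof}

\section{Concluding remarks and open problems}\label{sect:concl}

Condition~\ref{D1} was used only to ensure that $d$ is large and to find a subdigraph of large girth.
Without it, such a subdigraph need not exist, but we expect the conclusion to survive.

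\begin{conjecture}
In Theorem~\ref{thm:main}, condition~\ref{D1} can be replaced by the assumption that $d$ is sufficiently large in terms of $\nu$.
\end{conjecture}

For undirected graphs, the result of~\cite{DMMPS} holds under vertex expansion alone.
Our method needs control of edge counts, and does not give the directed version of that statement.

\begin{question}
Is there a constant $C$ such that an $n$-vertex digraph is Hamiltonian whenever each set $X$ of at most $n/(2C)$ vertices has at least $C|X|$ outneighbours and at least $C|X|$ inneighbours outside $X$, and there is an edge from $X$ to $Z$ for all disjoint sets $X,Z$ of size at least $n/(2C)$?
\end{question}

Finally, we return to perturbations by a random regular graph.
Theorem~\ref{thm:apps}(iii) shows that some constant degree suffices against every matching, but we have made no attempt to optimise it.
Degree $3$ is not enough, since only three cubic graphs have this property for all perfect matchings~\cite{AAAHST}.

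\begin{question}
What is the least $d$ such that, a.a.s., for every matching $M$ on the vertex set of $G_{n,d}$, the graph $M\cup G_{n,d}$ has a Hamilton cycle containing $M$?
\end{question}

\begin{thebibliography}{99}
\small
\bibitem{AAAHST} A.~Alahmadi, R.~E.~L.~Aldred, A.~Alkenani, R.~Hijazi, P.~Sol\'e and C.~Thomassen, Extending a perfect matching to a Hamiltonian cycle, \emph{Discrete Math. Theor. Comput. Sci.} 17 (2015).
\bibitem{AS} N.~Alon and J.~H.~Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.
\bibitem{BL} Y.~Bilu and N.~Linial, Lifts, discrepancy and nearly optimal spectral gap, \emph{Combinatorica} 26 (2006).
\bibitem{BFM} T.~Bohman, A.~Frieze and R.~Martin, How many random edges make a dense graph Hamiltonian?, \emph{Random Structures Algorithms} 22 (2003).
\bibitem{BJ} D.~Brada\v{c} and O.~Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.
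\bibitem{CDGHMM} M.~Christoph, N.~Dragani\'c, A.~Gir\~ao, E.~Hurley, L.~Michel and A.~M\"uyesser, Cycle-factors of regular graphs via entropy, arXiv:2507.19417.
\bibitem{CFM} C.~Cooper, A.~Frieze and M.~Molloy, Hamilton cycles in random regular digraphs, \emph{Combin. Probab. Comput.} 3 (1994).
\bibitem{Dirac} G.~A.~Dirac, Some theorems on abstract graphs, \emph{Proc. London Math. Soc.} 2 (1952).
\bibitem{DK} N.~Dragani\'c and P.~Keevash, P\'osa rotation through a random permutation, arXiv:2502.00489.
\bibitem{DKLMPS} N.~Dragani\'c, J.~Kim, H.~Lee, D.~Munh\'a Correia, M.~Pavez-Sign\'e and B.~Sudakov, Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions, arXiv:2507.22807.
\bibitem{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy and B.~Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.
\bibitem{EG} A.~Espuny D\'iaz and A.~Gir\~ao, Hamiltonicity of graphs perturbed by a random regular graph, \emph{Random Structures Algorithms} 62 (2023); arXiv:2101.06689.
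\bibitem{FNNPS} A.~Ferber, R.~Nenadov, A.~Noever, U.~Peter and N.~\v{S}kori\'c, Robust Hamiltonicity of random directed graphs, \emph{J. Combin. Theory Ser. B} 126 (2017).
\bibitem{Fink} J.~Fink, Perfect matchings extend to Hamilton cycles in hypercubes, \emph{J. Combin. Theory Ser. B} 97 (2007).
\bibitem{Fri} J.~Friedman, A proof of Alon's second eigenvalue conjecture and related problems, \emph{Mem. Amer. Math. Soc.} 195 (2008).
\bibitem{GH} A.~Ghouila-Houri, Une condition suffisante d'existence d'un circuit hamiltonien, \emph{C. R. Acad. Sci. Paris} 251 (1960).
\bibitem{GMS} S.~Glock, D.~Munh\'a Correia and B.~Sudakov, Hamilton cycles in pseudorandom graphs, arXiv:2303.05356.
\bibitem{HLMM} C.~Henderson, S.~Longbrake, D.~Mao and P.~Morawski, Hamilton cycles in regular graphs perturbed by a random 2-factor, arXiv:2506.21756.
\bibitem{HLW} S.~Hoory, N.~Linial and A.~Wigderson, Expander graphs and their applications, \emph{Bull. Amer. Math. Soc.} 43 (2006).
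\bibitem{HMMP} J.~Hyde, N.~Morrison, A.~M\"uyesser and M.~Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, arXiv:2311.03185.
\bibitem{Karp} R.~M.~Karp, A patching algorithm for the nonsymmetric traveling-salesman problem, \emph{SIAM J. Comput.} 8 (1979).
\bibitem{KS} M.~Krivelevich and B.~Sudakov, Sparse pseudo-random graphs are Hamiltonian, \emph{J. Graph Theory} 42 (2003).
\bibitem{KOT} D.~K\"uhn, D.~Osthus and A.~Treglown, Hamiltonian degree sequences in digraphs, \emph{J. Combin. Theory Ser. B} 100 (2010).
\bibitem{Kun} G.~Kun, Expanders have a spanning Lipschitz subgraph with large girth, arXiv:1303.4982.
\bibitem{MYZ} D.~Mao, F.~Yuan and W.~Zhou, Pancyclicity of graphs perturbed by a random $F$-factor, arXiv:2606.02160.
\bibitem{Mon} R.~Montgomery, Hamiltonicity in random directed graphs is born resilient, \emph{Combin. Probab. Comput.} 29 (2020).
\bibitem{Ore} O.~Ore, Studies on directed graphs, I, \emph{Ann. of Math.} 63 (1956).
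\bibitem{RW} R.~W.~Robinson and N.~C.~Wormald, Almost all regular graphs are Hamiltonian, \emph{Random Structures Algorithms} 5 (1994).
\bibitem{Wor} N.~C.~Wormald, Models of random regular graphs, in \emph{Surveys in Combinatorics, 1999}, Cambridge University Press, 1999.
\end{thebibliography}

\end{document}
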